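# Contrast source inversion with extra channels converges globally to the true contrast

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inverse medium scattering at one fixed frequency in dimensions two and three. We let the sources in the contrast source inversion (CSI) method be vector-valued and the contrast be matrix-valued. The CSI functional then becomes a convex function of a Gram matrix, and we prove that this relaxation loses no information about the true contrast. As a result, the CSI iteration converges to a global minimizer from every full-rank starting point. An adaptive version reaches the required accuracy from any starting point in polynomially many steps. The reconstruction error is logarithmic in the noise level for arbitrary bounded complex contrasts, and linear for contrasts that are piecewise constant on a known partition. We assume no smallness, smoothness, source condition or nonlinearity condition. We also show that scalar CSI can be trapped at a false contrast.

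## 1. Introduction

The CSI method of van den Berg and Kleinman [25] is a standard algorithm for nonlinear inverse scattering. Its objective is nonconvex. The basic question is whether an iteration of this kind can be guaranteed to find the true medium.

**Previous results.**

- Hu, Zhang and Zhang [16] proved that CSI with an $\ell_1$ proximal term converges to an approximate stationary point of the discrete objective. They leave open how that point relates to the true contrast. They also note that the hypotheses of even the local theory of Newton-type methods remain unverified at fixed frequency; see [10, Open Problem 3].
- Hohage and Weidling [15] proved logarithmic error bounds for global minimizers of the nonconvex Tikhonov functional, without a method for finding them.
- Reconstruction procedures based on complex geometrical optics (CGO) solutions are due to Nachman [20], Novikov [22] and Bukhgeim [7]. For unknowns in a known finite-dimensional space, Alberti and Santacesaria gave two globally convergent algorithms. One uses CGO boundary data in dimension at least three [2], and the other searches a lattice for an initial guess [3]. Carleman-weighted schemes such as [21] converge globally for truncated-series models.
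- Harrach [13] reformulated the piecewise constant Calderón problem as a convex program, with a cost vector obtained by compactness arguments. See [14] for a global solver for discretized elliptic problems with exact data.
- The convex lifting of Alberti, Petit and Sanna [1] is exact under a source condition, which they leave open for boundary data. Fang and Demanet [11] studied a rank-two lifting numerically.

**What is new.** We give an explicit convex relaxation of CSI and prove that it is exact and stable for all bounded contrasts (Proposition 1 and Theorem 4). We deduce global convergence with error bounds relative to the true contrast, including noise, discretization and finitely many directions (Theorem 2). To my knowledge, these are the first such results for a CSI-type method, and for a lifting relaxation of fixed-frequency inverse scattering. The algorithm uses plane-wave data and ordinary $L^2$ residuals. CGO solutions appear only in the proof.

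The optimization ideas draw on factorized semidefinite programming [8, 17] and on the role of full-support initialization in [9]. Related quadratic relaxations occur in robust control [23] and photonic design [18]. The stability proof adapts the arguments of [4, 5, 7, 24].

## 2. The method and the results

### The scattering problem

Let $n\in\{2,3\}$ and $\kappa>0$. Let $D\subset\{|x|<R\}$ be a cube and put $B=\{|x|<2R\}$. Functions on $D$ are extended by zero. Let $T$ be $\kappa^2$ times the outgoing volume potential, so that $(\Delta+\kappa^2)Tf=-\kappa^2f$. Its kernel is symmetric, and $T:L^2(D)\to H^2(B)$ is bounded.

The true contrast $m^\dagger\in L^\infty(D;\mathbb C)$ satisfies
$$\|m^\dagger\|_\infty\le M,\qquad \|(I-Tm^\dagger)^{-1}\|_{L^2(D)\to L^2(D)}\le M_1 .$$
The bound $M>0$ is known but arbitrary. The inverse exists whenever $\operatorname{Im}m^\dagger\ge0$.

Choose directions $\theta_1,\dots,\theta_J$ and weights $w_j>0$ that integrate polynomials of degree at most $3L$ exactly for the normalized measure on the sphere. Standard rules do this with $J=O(L^{n-1})$. The symbol $\|\cdot\|$ denotes a Euclidean, Frobenius or $L^2$ norm, with weights $w_j$ on every index that runs over directions. Put
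$$u_j^{\rm in}=e^{i\kappa\theta_j\cdot x},\qquad u_j^\dagger=(I-Tm^\dagger)^{-1}u_j^{\rm in},\qquad \omega_j^\dagger=m^\dagger u_j^\dagger,$$
$$(Af)_l=\int_De^{-i\kappa\theta_l\cdot x}f\,dx .$$
Up to a known factor, $A\omega_j^\dagger$ is the sampled far field. We are given data $d$ with $\|d-A\omega^\dagger\|\le\varepsilon$.

Divide $D$ into cubic pixels of side at most $\varepsilon$, and let $\Pi$ denote pixel averaging. Group the pixels into regions $D_\alpha$, on which the computed contrast will be constant. We treat two settings.

- **(G)** The contrast $m^\dagger$ is arbitrary, each pixel is a region, and $L\ge|\log\varepsilon|$.
- **(P)** The regions form a fixed partition, $m^\dagger$ is constant on each region, and $L\ge L_0$ for a constant $L_0$.

### The multichannel functional

Let the sources $\omega_j$ be pixelwise constant, with values in the *row* vectors of length $r$. We call their components channels. Only the first channel is illuminated.

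In the orthonormal basis indexed by pixels and directions, the sources form a matrix $W\in\mathbb C^{N\times r}$, where $N=J\cdot\#\{\text{pixels}\}$. With $\mathbf T=\Pi T$, the total fields are
$$U=(\Pi u^{\rm in})e_1^{\mathsf T}+\mathbf TW .$$
Let $W_\alpha$ and $U_\alpha$ consist of the $N_\alpha$ rows belonging to $D_\alpha$. Set $\nu=\varepsilon/\sqrt N$ and define
$$F(W,Y)=\sum_\alpha\|W_\alpha-U_\alpha m_\alpha-\nu Z_\alpha\|^2+\|AW-de_1^{\mathsf T}\|^2,\tag{1}$$
subject to
$$Y_\alpha=\begin{pmatrix}m_\alpha\\ Z_\alpha\end{pmatrix}\in\mathbb C^{(r+N_\alpha)\times r},\qquad \|Y_\alpha\|_{\rm op}\le M .$$

The slack $\nu Z$ has total norm at most $M\varepsilon$. Its purpose is to make the reduced functional differentiable. For $r=1$ and $\nu=0$, (1) is the usual CSI functional with constant weights.

Let $m(x)=m_\alpha$ on $D_\alpha$. **The reconstruction is the scalar entry $m_{11}(x)$.** Define
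$$\Psi(W)=\min_YF(W,Y),\qquad \Psi_*=\inf_{r,\,W}\Psi(W).$$

Let $\Lambda\succeq0$ range over block-diagonal matrices with blocks of orders $N_\alpha$. With $K=(I+\Lambda)^{-1}$, put
$$Q_\Lambda(W)=\operatorname{tr}\big((I-K)WW^*\big)-M^2\operatorname{tr}\big(\Lambda(UU^*+\nu^2I)\big)+\|AW-de_1^{\mathsf T}\|^2 .$$
Expanding gives, for some vector $c_\Lambda$,
$$\begin{aligned}Q_\Lambda(W)&=\operatorname{tr}(W^*G_\Lambda W)+2\operatorname{Re}(c_\Lambda^*We_1)+\text{const},\\ G_\Lambda&=I-K-M^2\mathbf T^*\Lambda\mathbf T+A^*A .\end{aligned}\tag{2}$$

**Proposition 1 (hidden convexity).** We have $\Psi(W)=\max_\Lambda Q_\Lambda(W)$, with a unique maximizer $\Lambda(W)$. Hence $\Psi$ is a convex function of $(We_1,WW^*)$. Moreover, $\Psi_*$ is the value of a semidefinite program with a matrix variable of order $2N+1$.

### Two iterations

Fix $0<s<\big((1+M\|T\|_{\rm op})^2+|D|\big)^{-1}$, where the operator norm is taken on $L^2(D)$.

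**Plain CSI.** Choose any $Y^k$ minimizing $F(W^k,\cdot)$. This is a separate convex problem on each region. Then set
$$g^k=\tfrac12\nabla_WF(W^k,Y^k),\qquad W^{k+1}=W^k-sg^k .$$

**Adaptive CSI.** Compute $Y^k$ and $g^k$ as above. Let $y$ be a unit eigenvector for the lowest eigenvalue of $G_{\Lambda(W^k)}$. Choose any $W^{k+1}$ with
$$\Psi(W^{k+1})\le\min\Big\{\Psi(W^k-sg^k),\ \min_{0\le t\le1}\Psi\big([\,W^k,\sqrt t\,y\,]\big)\Big\}.$$
The second candidate opens one new channel, and its line search is convex. Further descent steps, such as conjugate gradient sweeps, are allowed. By Proposition 1, one never needs to store more than $N+1$ channels.

**Theorem 2 (global convergence).** Let $0<\gamma<1$. There are $\varepsilon_0,L_0,C>0$, depending only on $D,\kappa,M,M_1,\gamma$ and, in setting (P), on the partition, such that the following holds for $0<\varepsilon\le\varepsilon_0$.

1. We have $\Psi_*\le C\varepsilon^2$. Every admissible $(W,Y)$ with $F(W,Y)\le\Psi_*+\varepsilon^2$ satisfies
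$$\begin{aligned}\|m_{11}-m^\dagger\|_{H^{-2}(\mathbb R^n)}&\le C|\log\varepsilon|^{-\gamma}&&\text{in (G)},\\ \|m_{11}-m^\dagger\|_\infty&\le C\varepsilon&&\text{in (P)}.\end{aligned}\tag{3}$$
2. Suppose the last $r-1$ columns of $W^0$ have rank $N$. For example, take $W^0=[w,tI]$ with any $w$ and any $t\ne0$. Then the iterates $W^k$ of plain CSI converge to a global minimizer of $\Psi$. In particular, (3) holds for all large $k$.
3. From any $W^0$, including a scalar one, adaptive CSI satisfies
$$\Psi(W^k)-\Psi_*\le C_0N^2\varepsilon^{-4}/k .$$
Here $C_0$ also depends on $s$ and on an upper bound for $\Psi(W^0)$. In particular, (3) holds for every $k\ge C_0N^2\varepsilon^{-6}$.

No early stopping is needed. One can take $N=O(\varepsilon^{-n}|\log\varepsilon|^{n-1})$, so the number of steps in part 3 is polynomial in $1/\varepsilon$.

In setting (G), cutting off the frequencies of $m_{11}$ above $\rho\ge1$ gives an $L^2$ error of at most
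$$C\rho^2|\log\varepsilon|^{-\gamma}+C\|\widehat{m^\dagger}\|_{L^2(|\xi|>\rho)}.$$
A suitable choice of $\rho$ therefore gives $L^2$ convergence as $\varepsilon\to0$ for every $m^\dagger$. If $m^\dagger\in H^\sigma(\mathbb R^n)$, it gives the rate $|\log\varepsilon|^{-\gamma\sigma/(\sigma+2)}$.

The extra channels cannot be dropped.

**Proposition 3.** Consider setting (P) with $n=3$ and the single region $D$. There are $\kappa,M,c>0$ and a constant $m^\dagger>0$ with the following property. For exact data, every $L$ and all small $\varepsilon$, the functional (1) with $r=1$ has a local minimizer with $|m-m^\dagger|\ge c$. This minimizer is a fixed point of plain CSI. The same holds with $\nu=0$.

Below, constants never depend on $r,N,L$ or $\varepsilon$. Scalar operators act componentwise on vector-valued functions, with the same $L^2$ operator norm. Products under integrals involve no complex conjugation.

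## 3. Proof of hidden convexity

Put $P=M^2(UU^*+\nu^2I)$, with diagonal blocks $P_\alpha\succ0$. Then
$$\{[U_\alpha,\nu I]Y_\alpha:\|Y_\alpha\|_{\rm op}\le M\}=\{V_\alpha:V_\alpha V_\alpha^*\preceq P_\alpha\}.$$
One inclusion is immediate. For the other, take $Y_\alpha=M^2[U_\alpha,\nu I]^*P_\alpha^{-1}V_\alpha$. Therefore
$$\Psi(W)=\min\{\|W-V\|^2:V_\alpha V_\alpha^*\preceq P_\alpha\text{ for all }\alpha\}+\|AW-de_1^{\mathsf T}\|^2 .\tag{4}$$

This problem is convex in $V$, and $V=0$ is strictly feasible. So strong duality holds and the multiplier $\Lambda$ is attained. The Lagrangian is minimized at $V=KW$, where its value is $Q_\Lambda(W)$. This proves the maximum formula, and convexity follows from (2).

The objective and constraints in (4) are affine in the Gram matrix of the rows of $e_1^{\mathsf T}$, $W$ and $V$. Every positive semidefinite matrix of order $2N+1$ with first entry $1$ is such a Gram matrix. This gives the semidefinite program.

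For uniqueness, let $\Lambda_0$ be a maximizer and put $K_0=(I+\Lambda_0)^{-1}$. Up to terms independent of $\Lambda$,
$$-Q_\Lambda(W)=\operatorname{tr}(KWW^*)+\operatorname{tr}(K^{-1}P).$$
Here $K$ ranges over the convex set of block-diagonal matrices with $0\prec K\preceq I$. The derivative at $K_0$ in the direction $K-K_0$ is therefore nonnegative. The Taylor remainder is
$$\operatorname{tr}\big((K^{-1}-2K_0^{-1}+K_0^{-1}KK_0^{-1})P\big)=\operatorname{tr}\big((\Lambda-\Lambda_0)K(\Lambda-\Lambda_0)P\big).$$
Together with $Q_{\Lambda_0}(W)\ge Q_0(W)$, this gives
$$Q_\Lambda(W)\le\Psi(W)-\frac{M^2\nu^2\|\Lambda-\Lambda_0\|^2}{1+\|\Lambda\|_{\rm op}},\qquad \operatorname{tr}\Lambda_0\le\frac{\|W\|^2}{M^2\nu^2}.\tag{5}$$
In particular, the maximizer is unique. ∎

We record two consequences. Being unique and locally bounded, $\Lambda(W)$ is continuous in $W$. If $Y$ is optimal at $W$, then $Q_{\Lambda(W)}\le\Psi\le F(\cdot,Y)$, with equality at $W$. Both outer functions are smooth. Hence $\Psi$ is $C^1$, and
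$$g(W):=\tfrac12\nabla\Psi(W)=\tfrac12\nabla_WF(W,Y)=G_{\Lambda(W)}W+c_{\Lambda(W)}e_1^{\mathsf T}.\tag{6}$$

Let $\lambda(W)=\max\{0,-\lambda_{\min}(G_{\Lambda(W)})\}$. Expanding $Q_{\Lambda(W)}$ about $W$ gives, for every $W'$,
$$\Psi(W)-\Psi(W')\le2\|g(W)\|\,\|W'-W\|+\lambda(W)\|W'-W\|^2 .\tag{7}$$
If the channel numbers differ, we append zero columns, which does not change $\Psi$.

## 4. The relaxation is exact and stable

This section involves no pixels. Let $m:D\to\mathbb C^{r\times r}$ be measurable with $\|m(x)\|_{\rm op}\le M$. Let $\omega_j\in L^2(D)$ be arbitrary row-valued sources. Define
$$E_j=\omega_j-(u_j^{\rm in}e_1^{\mathsf T}+T\omega_j)m,\qquad f_j=\omega_j-\omega_j^\dagger e_1^{\mathsf T},\qquad h=e_1^{\mathsf T}(m-m^\dagger I),$$
and let $\mathcal R=\|E\|+\|Af\|$ be the total residual. Substitution gives
$$f_j-(Tf_j)m=E_j+u_j^\dagger h .\tag{8}$$

**Theorem 4.** For every integer $1\le\ell\le L$ and every unit vector $e\in\mathbb C^r$,
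$$\|he\|_{H^{-2}(\mathbb R^n)}\le C\ell^{-\gamma}\|h\|_\infty+(C\ell)^{2\ell}\,\mathcal R .$$

Thus a matrix contrast that reproduces the exact data in all directions must have first row $(m^\dagger,0,\dots,0)$. The proof needs three lemmas.

**Lemma 5 (plane waves).** Let $v\in L^2(B)$ be scalar or column-valued, with $(\Delta+\kappa^2)v=0$. For $1\le\ell\le L$ and either sign, there are coefficients $b_j$ with
$$\|b\|\le(C\ell)^\ell\|v\|_{L^2(B)},\qquad \Big\|v-\sum_jw_jb_je^{\pm i\kappa\theta_j\cdot x}\Big\|_{L^2(D)}\le C2^{-\ell}\|v\|_{L^2(B)} .$$
Consequently, for row-valued $f\in L^2(D)$,
$$\Big|\int_Dfv\Big|\le\big((C\ell)^\ell\|Af\|+C2^{-\ell}\|f\|\big)\|v\|_{L^2(B)} .\tag{9}$$

*Proof.* Normalize $\|v\|_{L^2(B)}=1$. Expand $v=\sum_pv_p$, where $v_p=i^p\mathfrak j_p(\kappa|x|)\sigma_p(x/|x|)$ and $\sigma_p$ is a spherical harmonic of degree $p$. Here $\mathfrak j_p$ is the Bessel function if $n=2$ and the spherical Bessel function if $n=3$. The terms are orthogonal on every centered ball. Uniformly for bounded $t$,
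$$\mathfrak j_p(t)=\frac{\Gamma(n/2)}{\Gamma(p+n/2)}\Big(\frac t2\Big)^p\big(1+O(1/p)\big).$$
Hence $\|v_p\|_{L^2(|x|<R)}\le C2^{-p}\|v_p\|_{L^2(B)}$, and $\sigma=\sum_{p\le\ell}\sigma_p$ has norm at most $(C\ell)^\ell$. By the Funk–Hecke formula,
$$\sum_{p\le\ell}v_p(x)=\int e^{i\kappa\theta\cdot x}\sigma(\theta)\,d\theta .$$

Take $b_j=\sigma(\theta_j)$. Exactness of the quadrature gives $\|b\|=\|\sigma\|$. For $|x|<R$, the exponential differs from its Taylor polynomial of degree $2\ell$ by at most $(C/\ell)^{2\ell}$. The product of that polynomial with $\sigma$ is integrated exactly. So the quadrature error is at most $2(C/\ell)^{2\ell}\|\sigma\|\le C2^{-\ell}$.

Reflection $x\mapsto-x$ gives the other sign. Then (9) follows from Cauchy–Schwarz. ∎

**Lemma 6 (special solutions).** On $B$, put $q=\kappa^2(I+m)$ and $q^\dagger=\kappa^2(1+m^\dagger)$.

(a) For every column-valued $\varphi\in L^2(B)$, the equation $(\Delta+q)v=\varphi$ has a solution with $\|v\|\le C\|\varphi\|$.

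(b) Suppose that $|\int_D\psi hv|\le\eta\|\psi\|\|v\|$ for all scalar $\psi$ and column-valued $v$ in $L^2(B)$ with $(\Delta+q^\dagger)\psi=0$ and $(\Delta+q)v=0$. Then, for unit $e$ and all $\tau$ above a constant $\tau_0$,
$$\|he\|_{H^{-2}}\le C\tau^{-\gamma}\|h\|_\infty+Ce^{C\tau}\eta .$$

*Proof.* **Step 1: right inverses.** We use phases $\Phi$ with $\Delta e^\Phi=0$ and $|\Phi|\le C\tau$ on $B$. For each we need an operator $S$ on $L^2(B)$ with
$$\Delta(e^\Phi S\varphi)=e^\Phi\varphi,\qquad \|S\|_{\rm op}\le C\tau^{-\beta}.\tag{10}$$

If $n=3$, take $\Phi=i\zeta\cdot x$ with $\zeta\cdot\zeta=0$ and $|\operatorname{Im}\zeta|=\tau\ge1$. Then (10) holds with $\beta=1$ by [12, 24].

If $n=2$, use a complex coordinate $z$ and set $\beta=(1+\gamma)/2$. For $|a|\le3R/2$, put
$$\Phi=i\tau(z-a)^2,\qquad \Phi'=i\tau(\bar z-\bar a)^2,\qquad \chi=e^{\Phi+\Phi'} .$$
Note that $|\chi|=1$. The Cauchy transforms $\partial^{-1}$ and $\bar\partial^{-1}$ on $B$ map $L^2$ boundedly into $H^1$, and their kernels are antisymmetric. Since $\Delta=4\partial\bar\partial$, the operators
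$$S=\tfrac14\bar\partial^{-1}\bar\chi\,\partial^{-1}\chi,\qquad S'=\tfrac14\partial^{-1}\bar\chi\,\bar\partial^{-1}\chi$$
satisfy the identity in (10) for $\Phi$ and $\Phi'$ respectively.

To bound them, define $p\in(1,2)$ by $\beta=3/2-1/p$. We claim that
$$\Big|\int_B\bar\chi\varphi\Big|\le C\tau^{-\beta}\|\varphi\|_{W^{1,p}(B)} .\tag{11}$$
Split the integral with a smooth cutoff at $|z-a|\approx t:=\tau^{-1/2}$. By the embedding $W^{1,p}\subset L^{2p/(2-p)}$, the inner part is at most $Ct^{3-2/p}\|\varphi\|_{W^{1,p}}$. In the outer part, integrate by parts using $\partial\bar\chi=-2i\tau(z-a)\bar\chi$. By Hölder's inequality, that part is at most
$$\frac C\tau\Big(\|\varphi\|_{L^1(\partial B)}+\int_{B\cap\{|z-a|>t\}}\Big(\frac{|\nabla\varphi|}{|z-a|}+\frac{|\varphi|}{|z-a|^2}\Big)\Big)\le\frac C\tau\,t^{1-2/p}\|\varphi\|_{W^{1,p}} .$$
This proves (11). Now
$$\int(S\varphi_1)\varphi_2=-\frac14\int\bar\chi\,\partial^{-1}(\chi\varphi_1)\,\bar\partial^{-1}\varphi_2,$$
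and multiplication is bounded from $H^1\times H^1$ to $W^{1,p}$. So (11) gives the norm bound in (10). The same argument applies to $S'$.

**Step 2: solutions.** For $\tau\ge\tau_0$ we have $\|Sq\|_{\rm op}\le1/2$. Taking $\tau=\tau_0$ and $v=e^\Phi(I+Sq)^{-1}S(e^{-\Phi}\varphi)$ proves (a).

Given two phases $\Phi,\Phi'$ with right inverses $S,S'$, the Neumann series also gives solutions
$$\psi=e^\Phi(1+\rho^\dagger),\qquad v=e^{\Phi'}(e+\rho),$$
where
$$\rho^\dagger=-Sq^\dagger(1+\rho^\dagger),\qquad \rho=-S'q(e+\rho),\qquad \|\rho^\dagger\|+\|\rho\|\le C\tau^{-\beta}.$$
Under the hypothesis of (b), it follows that
$$\Big|\int e^{\Phi+\Phi'}he\Big|\le Ce^{C\tau}\eta+\Big|\int e^{\Phi+\Phi'}(\rho^\dagger he+h\rho+\rho^\dagger h\rho)\Big| .\tag{12}$$

**Step 3: part (b) for $n=3$.** For $|\xi|\le\tau$, choose orthonormal vectors $a_1,a_2\perp\xi$. Use the phases $i\zeta\cdot x$ and $i\zeta'\cdot x$, where
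$$\zeta=-\xi/2+\sqrt{\tau^2-|\xi|^2/4}\;a_1+i\tau a_2,\qquad \zeta'=-\xi-\zeta .$$
Then (12) gives $|\widehat{he}(\xi)|\le Ce^{C\tau}\eta+C\tau^{-1}\|h\|_\infty$. The weight $(1+|\xi|^2)^{-2}$ is integrable. Frequencies above $\tau$ contribute at most $C\tau^{-2}\|h\|_\infty$ to the $H^{-2}$ norm. This proves (b).

**Step 4: part (b) for $n=2$.** We average over $a$. For $\varphi$ independent of $a$, we claim that
$$\int_{|a|\le3R/2}\|\partial^{-1}(\chi\varphi)\|^2\,da\le C\tau^{-2}\log\tau\,\|\varphi\|^2\le C\tau^{-2\beta}\|\varphi\|^2,\tag{13}$$
and likewise for $\bar\partial^{-1}$. By duality, $\|\partial^{-1}(\chi\varphi)\|\le C\|1_B\chi\varphi\|_{H^{-1}(\mathbb R^2)}$. Up to a unimodular factor, the Fourier transform of $1_B\chi\varphi$ is a translate by $4\tau\bar a$ of the one for $a=0$. So (13) follows from Plancherel's theorem and
$$\sup_\xi\int_{|a|\le3R/2}\frac{da}{1+|\xi-4\tau\bar a|^2}\le C\tau^{-2}\log\tau .$$

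By antisymmetry of the Cauchy kernel,
$$\int\chi h\rho=\frac14\int\bar\chi\;\partial^{-1}(\chi h)\;\bar\partial^{-1}(\chi qe+\chi q\rho).$$
Apply (13) to $h$ and $qe$, and use $\|\rho\|\le C\tau^{-\beta}$. By Cauchy–Schwarz, this expression has $L^1(da)$ norm at most $C\tau^{-2\beta}\|h\|_\infty$. The term $\rho^\dagger he$ is treated in the same way. The term $\rho^\dagger h\rho$ satisfies this bound for each $a$.

Let $k_\tau(z)=\frac{2\tau}\pi e^{2i\tau\operatorname{Re}z^2}$. Since $2\beta-1=\gamma$, (12) yields
$$\|k_\tau*(he)\|_{L^1(|a|\le3R/2)}\le Ce^{C\tau}\eta+C\tau^{-\gamma}\|h\|_\infty .$$
Also $\widehat{k_\tau}(\xi)=e^{-i(\xi_1^2-\xi_2^2)/(8\tau)}$, so
$$\|k_\tau*(he)-he\|_{H^{-2}}\le C\tau^{-1}\|h\|_\infty .$$
Since $h$ is supported in $D$, it suffices to test $he$ against $H^2$ functions supported in $|a|\le3R/2$. The last two estimates and the embedding $H^2\subset L^\infty$ then prove (b). ∎

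**Lemma 7 (uniform coercivity).** If $L$ exceeds a fixed constant, then every row-valued $f\in L^2(D)$ satisfies
$$\|f\|\le C\big(\|f-(Tf)m\|+\|Af\|\big).$$

*Proof.* Given a column-valued $\varphi\in L^2(D)$, solve $(\Delta+q)v=-\kappa^2\varphi$ by Lemma 6(a). Then $v^0=v-T(mv+\varphi)$ solves the Helmholtz equation in $B$, and $\|v^0\|\le C\|\varphi\|$. By symmetry of $T$,
$$\int_D(Tf)\varphi=\int_D(f-(Tf)m)v-\int_Dfv^0 .\tag{14}$$
By (9),
$$\|Tf\|_{L^2(D)}\le C\big(\|f-(Tf)m\|+(C\ell)^\ell\|Af\|+2^{-\ell}\|f\|\big).$$
Insert this into $\|f\|\le\|f-(Tf)m\|+M\|Tf\|_{L^2(D)}$. Fix $\ell$ large enough to absorb the last term. ∎

*Proof of Theorem 4.* For bounded $\ell$ the claim is trivial after enlarging $C$, so assume $\ell$ is large. Let $\psi,v$ be any solutions as in Lemma 6(b), each of norm one.

The function $\psi-T(m^\dagger\psi)$ solves the Helmholtz equation in $B$. Let $b_j$ be its coefficients from Lemma 5, with the plus sign. Put $u_b=\sum_jw_jb_ju_j^\dagger$, and define $f_b$ and $E_b$ in the same way. Applying $(I-Tm^\dagger)^{-1}$ to the approximation error gives
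$$\|\psi-u_b\|_{L^2(D)}\le C2^{-\ell}.$$
Cauchy–Schwarz, followed by (8) and Lemma 7, gives
$$\|E_b\|+\|Af_b\|\le(C\ell)^\ell\mathcal R,\qquad \|f_b\|\le(C\ell)^\ell\mathcal R+C\|h\|_\infty .$$

Put $v^0=v-T(mv)$. By (8), and (14) with $\varphi=0$,
$$\int_D\psi hv=\int_D(\psi-u_b)hv+\int_Df_bv^0-\int_DE_bv .$$
Estimate the middle term by (9). This verifies the hypothesis of Lemma 6(b) with
$$\eta=(C\ell)^{2\ell}\mathcal R+C2^{-\ell}\|h\|_\infty .$$
Apply that lemma with $\tau=c\ell$, where $c>0$ is so small that $e^{C\tau}\le2^{\ell/2}$. ∎

## 5. Proof of Theorem 2

### Part 1: accuracy

Both $T$ and $T^*$ map $L^2(D)$ boundedly into $H^1(D)$. Poincaré's inequality on the pixels therefore gives
$$\|(I-\Pi)T\|_{\rm op}+\|T(I-\Pi)\|_{\rm op}+\|A(I-\Pi)\|_{\rm op}\le C\varepsilon,$$
and $\|(I-\Pi)u^{\rm in}\|+\|(I-\Pi)u^\dagger\|\le C\varepsilon$.

Take $r=1$, $W=\Pi\omega^\dagger$, $m=\Pi m^\dagger$ and $Z=0$. This choice is admissible in both settings. We have $U=\Pi u^\dagger+O(\varepsilon)$ and
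$$\Pi\omega^\dagger-(\Pi m^\dagger)(\Pi u^\dagger)=\Pi\big(m^\dagger(I-\Pi)u^\dagger\big)=O(\varepsilon).$$
The data residual is also $O(\varepsilon)$. Hence $\Psi_*\le C\varepsilon^2$.

Now let $(W,Y)$ be any admissible pair. The same approximation bounds, together with $\|\nu Z\|\le M\varepsilon$, give
$$\mathcal R\le2\sqrt F+C\varepsilon(1+\|W\|).$$
By (8) and Lemma 7, $\|W\|\le C(1+\mathcal R)$. For small $\varepsilon$ these combine to give
$$\|W\|\le C(1+\sqrt F),\qquad \mathcal R\le C(\sqrt F+\varepsilon).\tag{15}$$
In particular, $F\le\Psi_*+\varepsilon^2$ implies $\mathcal R\le C\varepsilon$.

In setting (G), apply Theorem 4 with $e=e_1$ and
$$\ell=\Big\lfloor\frac{|\log\varepsilon|}{4\log|\log\varepsilon|}\Big\rfloor .$$
Then $\|h\|_\infty\le2M$, and $(C\ell)^{2\ell}\le\varepsilon^{-1/2}$ for small $\varepsilon$. Using an exponent slightly larger than $\gamma$ in Theorem 4 absorbs the double logarithm and gives (3).

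In setting (P), $h$ is constant on each region. Testing against one fixed bump function in each region gives $\|h\|_\infty\le C\sup_{|e|=1}\|he\|_{H^{-2}}$. Fix $\ell$ so large that the first term in Theorem 4 is absorbed, and take $L_0\ge\ell$. Then $\|h\|_\infty\le C\mathcal R\le C\varepsilon$.

### Part 2: plain CSI

Since $\|A\|_{\rm op}^2\le|D|$, the quadratic part of $F(\cdot,Y)$ has norm less than $1/s$. Hence
$$\Psi(W-sg(W))\le\Psi(W)-s\|g(W)\|^2 .\tag{16}$$
By (15) the iterates are bounded. Let $\bar W$ be an accumulation point, and put $\delta_k=\Psi(W^k)-\Psi(\bar W)\downarrow0$.

**The sequence converges.** If some $\delta_k=0$, the sequence is constant from that index on. Otherwise, note that $\Psi$ is $C^1$ and semialgebraic. The Łojasiewicz inequality [6] gives $\vartheta\in(0,1)$ such that $|\Psi(W)-\Psi(\bar W)|^\vartheta\le c_1\|g(W)\|$ near $\bar W$. The constants in this paragraph may depend on the discrete problem. For $W^k$ in this neighborhood, concavity and (16) give
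$$\delta_k^{1-\vartheta}-\delta_{k+1}^{1-\vartheta}\ge(1-\vartheta)\delta_k^{-\vartheta}s\|g^k\|^2\ge\frac{1-\vartheta}{c_1}\|W^{k+1}-W^k\| .$$
Sum from an index at which $W^k$ is sufficiently close to $\bar W$. This shows that the sequence stays in the neighborhood and has finite length. So $W^k\to\bar W$ and $g(\bar W)=0$.

**The limit is a global minimizer.** Let $W_\perp^k$ denote the last $r-1$ columns of $W^k$. By (6),
$$W_\perp^{k+1}=H_kW_\perp^k,\qquad H_k=I-sG_{\Lambda(W^k)} .$$
By (2), $G_\Lambda\preceq(1+|D|)I$, so $H_k\succ0$. Hence every $W_\perp^k$ has rank $N$. By continuity of $\Lambda$, we have $H_k\to\bar H=I-sG_{\Lambda(\bar W)}\succeq0$.

Suppose that $\lambda(\bar W)>0$. Then the top eigenvalue $a$ of $\bar H$ exceeds $1$. Choose $b\in[1,a)$ bounding the other eigenvalues, and choose $\eta>0$ with $a-2\eta>b+2\eta$. Take $k_0$ such that $\|H_k-\bar H\|_{\rm op}\le\eta$ for $k\ge k_0$.

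Split vectors as $x=x_++x_-$ along the top eigenspace and its orthogonal complement. If $|x_-|\le|x_+|$ and $k\ge k_0$, then
$$|(H_kx)_+|\ge(a-2\eta)|x_+|,\qquad |(H_kx)_-|\le(b+2\eta)|x_+| .$$
Thus this cone is invariant, and its nonzero vectors grow geometrically. Since $W_\perp^{k_0}$ has rank $N$, its range contains a top eigenvector. So $W_\perp^k$ is unbounded, a contradiction.

Therefore $\lambda(\bar W)=0$, and (7) gives $\Psi(\bar W)=\Psi_*$.

### Part 3: adaptive CSI

Constants may now depend on $s$ and on a bound for $\Psi(W^0)$. By (15), the set $\{\Psi\le\Psi(W^0)\}$ is bounded uniformly in the number of channels. Put $\delta_k=\Psi(W^k)-\Psi_*$ and $\lambda_k=\lambda(W^k)$. Letting $W'$ run through a minimizing sequence in (7) gives
$$\delta_k\le C(\|g^k\|+\lambda_k).\tag{17}$$

Suppose $\lambda_k>0$. For $t\in[0,1]$, put $W_t=[W^k,\sqrt t\,y]$ and $\Lambda_t=\Lambda(W_t)$, so that $\Lambda_0=\Lambda(W^k)$. By (5), $1+\|\Lambda_t\|_{\rm op}\le C\nu^{-2}$. The resolvent identity gives $\|G_{\Lambda_t}-G_{\Lambda_0}\|_{\rm op}\le C\|\Lambda_t-\Lambda_0\|$. Using (2) and (5),
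$$\begin{aligned}\Psi(W_t)&=Q_{\Lambda_t}(W^k)+t\,y^*G_{\Lambda_t}y\\&\le\Psi(W^k)-c\nu^4\|\Lambda_t-\Lambda_0\|^2-t\lambda_k+Ct\|\Lambda_t-\Lambda_0\|\\&\le\Psi(W^k)-t\lambda_k+C\nu^{-4}t^2 .\end{aligned}$$

Minimize over $t$ and combine with (16). Whether or not $\lambda_k>0$, we obtain
$$\delta_k-\delta_{k+1}\ge\max\big\{s\|g^k\|^2,\ \min(\lambda_k/2,\ c\nu^4\lambda_k^2)\big\}\ge c'\nu^4\delta_k^2 .$$
The last step uses (17), $\nu\le1$ and $\delta_k\le\Psi(W^0)$. As long as the gaps are positive, $1/\delta_{k+1}\ge1/\delta_k+c'\nu^4$. Therefore $\delta_k\le1/(c'\nu^4k)$, which is the claim because $\nu^{-4}=N^2\varepsilon^{-4}$. ∎

## 6. Proof of Proposition 3

Let $T_0$ be the operator on $L^2(D)$ with kernel $1/(4\pi|x-y|)$. It is compact and positive definite. Let $\mu_k$ be its distinct eigenvalues, and let $c_k$ be the squared norm of the projection of $1$ onto the corresponding eigenspace. Put
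$$\omega(q)=q(I-qT_0)^{-1}1,\qquad a(q)=\int_D\omega(q)=\sum_k\frac{c_kq}{1-q\mu_k}.$$
Since $\Delta T_01=-1$, the function $1$ is not an eigenfunction. So $a$ has at least two poles. On the real axis $a'>0$, and between consecutive poles $a$ takes every real value.

We can therefore choose $0<q^\dagger<1/\|T_0\|_{\rm op}<q'$ with $a(q')=a(q^\dagger)$. After a small change of $q^\dagger$, the operator $I-q'T_0$ is invertible. Define
$$F_0(\omega,q)=\sum_jw_j\Big(\|\omega_j-q(1+T_0\omega_j)\|^2+\Big|\int_D\omega_j-a(q^\dagger)\Big|^2\Big).$$
Let $z'$ be the point with $q=q'$ and all $\omega_j=\omega(q')$. For complex $q$ near $q'$, invertibility of $I-qT_0$ and $a'(q')\ne0$ give
$$\sqrt{F_0(\omega,q)}\ge c\big(\|\omega-\omega(q)\|+|a(q)-a(q')|\big)\ge c'\|(\omega,q)-z'\| .$$
Fix a radius $\rho<(q'-q^\dagger)/2$ within which this holds.

Set $m^\dagger=q^\dagger/\kappa^2$ and $M=2q'/\kappa^2$. As $\kappa\to0$, we have $\kappa^{-2}T=T_0+O(\kappa)$, and all plane waves equal $1+O(\kappa)$. Hence
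$$\kappa^2\sqrt{F(W,Y)}=\sqrt{F_0(\kappa^2\omega,\kappa^2m)}+O(\kappa+\varepsilon),$$
uniformly in the directions and for bounded $\kappa^2\omega$.

Minimize $F$ over the compact set of admissible pairs with $\|(\kappa^2\omega,\kappa^2m)-z'\|\le\rho$. Where this distance equals $\rho$, we have $\kappa^2\sqrt F\ge c'\rho-O(\kappa+\varepsilon)$. At the pixel average of $z'$, with $Z=0$, we have $\kappa^2\sqrt F=O(\kappa+\varepsilon)$.

Fix $\kappa$ small. For all small $\varepsilon$, the minimizer lies at distance less than $\rho$. It is therefore a local minimizer of $F$, and it satisfies $|m-m^\dagger|\ge\rho/\kappa^2$. Since $F$ is convex in $W$ and in $Y$ separately, $Y$ is optimal for $W$ and the gradient in $W$ vanishes. The argument is unchanged if $\nu=0$. ∎

## 7. Scope

The results concern full-aperture data and the multichannel form of CSI. They do not settle the convergence of the classical Newton or Landweber iterations. Logarithmic rates in setting (G) are expected from exponential instability [19], but we do not claim that our exponents or step counts are optimal. The constants may grow rapidly with $\kappa$ and $M$. For $r>1$ the contrast update is a convex problem rather than a closed formula, and we make no claim about practical speed.

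## References

1. G. S. Alberti, R. Petit, S. Sanna, *A convex lifting approach for the Calderón problem*, arXiv:2507.00645.
2. G. S. Alberti, M. Santacesaria, *Calderón's inverse problem with a finite number of measurements*, arXiv:1803.04224.
3. G. S. Alberti, M. Santacesaria, *Infinite-dimensional inverse problems with finite measurements*, arXiv:1906.10028.
4. G. Alessandrini, *Stable determination of conductivity by boundary measurements*, Appl. Anal. 27 (1988).
5. E. Blåsten, O. Imanuvilov, M. Yamamoto, *Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials*, Inverse Probl. Imaging 9 (2015).
6. J. Bolte, A. Daniilidis, A. Lewis, *The Łojasiewicz inequality for nonsmooth subanalytic functions with applications to subgradient dynamical systems*, SIAM J. Optim. 17 (2007).
7. A. L. Bukhgeim, *Recovering a potential from Cauchy data in the two-dimensional case*, J. Inverse Ill-Posed Probl. 16 (2008).
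8. S. Burer, R. Monteiro, *A nonlinear programming algorithm for solving semidefinite programs via low-rank factorization*, Math. Program. 95 (2003).
9. L. Chizat, F. Bach, *On the global convergence of gradient descent for over-parameterized models using optimal transport*, NeurIPS (2018).
10. D. Colton, R. Kress, *Looking back on inverse scattering theory*, SIAM Rev. 60 (2018).
11. Z. Fang, L. Demanet, *Lift and Relax for PDE-constrained inverse problems in seismic imaging*, arXiv:2006.16492.
12. P. Hähner, *A periodic Faddeev-type solution operator*, J. Differential Equations 128 (1996).
13. B. Harrach, *The Calderón problem with finitely many unknowns is equivalent to convex semidefinite optimization*, arXiv:2203.16779.
14. B. Harrach, *A fully globalized solver for discretized inverse elliptic coefficient problems with exact data*, arXiv:2609.03631.
15. T. Hohage, F. Weidling, *Verification of a variational source condition for acoustic inverse medium scattering problems*, Inverse Problems 31 (2015).
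16. Q. Hu, B. Zhang, H. Zhang, *Convergent and efficient iteratively regularized contrast source inversion-type methods for inverse medium scattering problems*, arXiv:2512.10260.
17. M. Journée, F. Bach, P.-A. Absil, R. Sepulchre, *Low-rank optimization on the cone of positive semidefinite matrices*, SIAM J. Optim. 20 (2010).
18. Z. Kuang, O. D. Miller, *Computational bounds to light–matter interactions via local conservation laws*, Phys. Rev. Lett. 125 (2020).
19. N. Mandache, *Exponential instability in an inverse problem for the Schrödinger equation*, Inverse Problems 17 (2001).
20. A. Nachman, *Reconstructions from boundary measurements*, Ann. of Math. 128 (1988).
21. P. M. Nguyen, L. H. Nguyen, H. T. T. Vu, *A global approach for the inverse scattering problem using a Carleman contraction map*, arXiv:2404.04145.
22. R. G. Novikov, *Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$*, Funct. Anal. Appl. 22 (1988).
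23. J. S. Shamma, *Robust stability with time-varying structured uncertainty*, IEEE Trans. Automat. Control 39 (1994).
24. J. Sylvester, G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987).
25. P. M. van den Berg, R. E. Kleinman, *A contrast source inversion method*, Inverse Problems 13 (1997).
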